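\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheo}{Theorem on the Derrida--Hilhorst singularity}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate,1]{label=(\roman*)}
\newcommand{\defeq}{\vcentcolon=}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\newcommand{\im}{\mathbf i}
\newcommand{\om}{\omega}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\PF}{\mathcal L}
\newcommand{\nn}{\mathsf n}
\newcommand{\dd}{\,\mathrm d}
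\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The Derrida--Hilhorst singularity]{The Derrida--Hilhorst singularity for independent and dependent disorder and applications to random walks and spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lyapunov exponent of products of the random Ising transfer matrices $\left(\begin{smallmatrix}1&\e\\ \e Z_n&Z_n\end{smallmatrix}\right)$ is expanded, as $\e\to0$, up to and including its first singular term. For independent $Z_n$ with $\E Z_1^\alpha=1$ this proves the 1983 conjecture of Derrida and Hilhorst for every $\alpha>0$, under the optimal moment condition and with an explicit amplitude. The theorems also cover lattice disorder, where the amplitude is log-periodic, and disorder which depends on its whole history. They are obtained by combining a Thouless formula with renewal theory for dependent interarrival times. Exact asymptotics follow for the return probability of transient random walks in random environment and for the pseudo-gap of random hopping chains.
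\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Random Ising transfer matrices}
Products of random matrices describe disordered systems in statistical mechanics (such as spin chains and layered planar Ising models), in spectral theory (such as random hopping chains) and in probability (such as random walks in random environment). Their growth rate, the Lyapunov exponent, can rarely be computed. One therefore asks how it behaves near parameters at which the matrices commute. The standard example is built from a stationary sequence $(Z_n)_{n\in\mathbb Z}$ of positive random variables, the \emph{disorder}, and a parameter $\e\in(0,1)$:
\[
 M_n\defeq\begin{pmatrix}1&\e\\ \e Z_n&Z_n\end{pmatrix},\qquad
 L(\e)\defeq\lim_{n\to\infty}n^{-1}\E\log\|M_n\cdots M_1\|.
\]
Up to explicit terms, $L(\e)$ is the free energy of the Ising chain with coupling $-\frac12\log\e$ in the random field $-\frac12\log Z_n$. Matrices of this type also govern the McCoy--Wu model \cite{MW}.

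Suppose that the $Z_n$ are independent and identically distributed (i.\,i.\,d.), that $\E\log Z_1<0$ and that $\E Z_1^\alpha=1$ for some $\alpha>0$. Derrida and Hilhorst \cite{DH} predicted that
\begin{equation}\label{eq:exp}
 L(\e)=\sum_{1\le k<\alpha}(-1)^{k+1}\ell_k\e^{2k}+R(\e),
\end{equation}
where, for some $C>0$ and as $\e\to0$,
\begin{equation}\label{eq:conj}
 R(\e)\sim\begin{cases}(-1)^{\lfloor\alpha\rfloor}C\e^{2\alpha}&:\alpha\notin\mathbb N,\\
 (-1)^{\alpha+1}C\e^{2\alpha}\log(1/\e)&:\alpha\in\mathbb N.\end{cases}
\end{equation}
A solvable example led them to expect a log-periodic function in place of $C$ for special laws. See \cite{CLNP} for further physical arguments and \cite{Havret} for the formulation as a conjecture.

Genovese, Giacomin and Greenblatt \cite{GGG} proved \eqref{eq:conj}, with a power-saving error, for $\alpha\in(0,1)$ when $Z_1$ has a $\mathcal C^1$ density with compact support in $(0,\infty)$. Havret \cite{Havret} established the polynomial part of \eqref{eq:exp}, together with bounds on $R$ which do not determine its asymptotics. The diffusion limit is exactly solvable \cite{CGG}. The balanced case $\E\log Z_1=0$, which we do not consider, is treated in \cite{GG}. To our knowledge \eqref{eq:conj} has remained open for every $\alpha\ge1$, and for general laws when $\alpha<1$.

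In the present article we prove the conjecture for all $\alpha>0$. We also drop independence. Besides i.\,i.\,d.\ disorder with $\E[Z_1^\alpha\log^+Z_1]<\infty$, called setting (I), we treat a setting (H) in which $\log Z_n$ is a H\"older continuous function of the entire history of a finite-state process. It includes functions of irreducible aperiodic finite Markov chains of any order.

Our approach rests on an idea of Kombrink \cite{Kom}, which extends work of Lalley \cite{Lalley}. In a renewal function both the interarrival times and the test function may depend on the whole history, and if they do so H\"older continuously, then the asymptotics can be read off from the poles of the resolvent of a Ruelle-Perron-Frobenius operator. The difficulty in \eqref{eq:conj} is that for $\alpha>1$ the singular term is hidden behind larger regular ones. We remove it in three steps. First, we write
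\[
 L(\e)=\int\log(1+\e^2s)\dd N(s)
\]
with a \emph{positive} measure $N$. This is a version of the Thouless formula \cite{Thouless}. The $\ell_k$ become multiples of the moments of $N$, and $R$ is governed by the tail of $N$. Second, we show that this tail is produced by rare stretches of disorder, each of which contributes a single point, close to the sum of the products $Z_{i+1}\cdots Z_j$ over the stretch. Third, we reduce the tail of this sum to a renewal function. Its interarrival times are the $\log Z_n$, and its test function is a conditional expectation given the history.

As in renewal theory, there is a lattice -- non-lattice dichotomy (Defn.~\ref{defn:lattice}). The outcome is summarised below; Thm.~\ref{thm:DH} gives the constants in all cases.

\begin{mtheo}
In both settings (I) and (H) there are $\ell_k>0$ and $c>0$ such that the remainder in \eqref{eq:exp} behaves as follows as $\e\to0$.
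\begin{enumerate}
\item If $\alpha\notin\mathbb N$ and the disorder is non-lattice, then
\[
 R(\e)\sim\frac{\pi c}{\sin(\pi\alpha)}\,\e^{2\alpha}.
\]
\item If $\alpha\notin\mathbb N$ and the disorder is lattice, then $R(\e)\sim(-1)^{\lfloor\alpha\rfloor}\Phi(\log\e^2)\,\e^{2\alpha}$ with a strictly positive, real-analytic, periodic function $\Phi$.
\item If $\alpha\in\mathbb N$, then in either case $R(\e)\sim(-1)^{\alpha+1}\,2c\,\e^{2\alpha}\log(1/\e)$.
\end{enumerate}
In setting (I), with $Y\defeq Z_1+Z_1Z_2+Z_1Z_2Z_3+\cdots$,
\begin{equation}\label{eq:ciid}
 c=\frac{\big(\E[(1+Y)^\alpha-Y^\alpha]\big)^2}{\alpha\,\E[Z_1^\alpha\log Z_1]}.
\end{equation}
\end{mtheo}

\subsection{An Application -- Return probabilities in a random environment}\label{sec:app}
Given the disorder, let a particle at $j\in\mathbb Z$ step to $j-1$ with probability $Z_j/(1+Z_j)$ and to $j+1$ otherwise. Start it at $0$ and let $\varrho_k$ be the probability, averaged over the disorder, that it is at $0$ at time $2k$. The measure $N$ turns out to describe the spectrum of this walk as well. For non-lattice disorder and every $\alpha>0$ we obtain
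\[
 \varrho_k\sim2c\,\Gamma(1+\alpha)\,k^{-\alpha}\qquad\text{as }k\to\infty,
\]
with the same constant $c$ as above (Cor.~\ref{cor:walk}). The same method gives the density of states of random hopping chains near the centre of the band (Cor.~\ref{cor:hop}).

\begin{example}
For integer $\alpha$ the constant \eqref{eq:ciid} is elementary.
\begin{enumerate}[label=(\alph*)]
\item If $\alpha=1$, then $c=1/\E[Z_1\log Z_1]$. Thus, $L(\e)\sim2c\,\e^2\log(1/\e)$ and, in the non-lattice case, $\varrho_k\sim2c/k$.
\item If $\alpha=2$, then $\E Y=\E Z_1/(1-\E Z_1)$, whence
\[
 L(\e)-\ell_1\e^2\sim-\Big(\frac{1+\E Z_1}{1-\E Z_1}\Big)^2\,\frac{\e^4\log(1/\e)}{\E[Z_1^2\log Z_1]}.
\]
\end{enumerate}
\end{example}

The exponent $\alpha$ entered the theory of these walks in \cite{KKS}, and the averaged return probability of the continuum model is computed in \cite{BCGL}. The tail of $Y$ was found by Kesten \cite{Kesten}, Grincevi\v{c}ius \cite{Grin} and Goldie \cite{Goldie}; see \cite{Roit} for dependent coefficients. For i.\,i.\,d.\ non-lattice disorder, tail estimates closely related to our third step appear in \cite{KKS,ESZ,BDMZ}. In particular, the square in \eqref{eq:ciid} is the one that Enriquez, Sabot and Zindy \cite{ESZ} found in the stable limit law of the walk.

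\subsection{Organisation of the article}
Sec.~\ref{sec:prelim} defines the two settings and the constants. The main results (Thms.~\ref{thm:RT} to \ref{thm:DH}) are stated in Sec.~\ref{sec:main} and their corollaries in Sec.~\ref{sec:cor}. All proofs are given in Sec.~\ref{sec:proofs}.

\section{Ruelle-Perron-Frobenius Theory -- the tilted disorder}\label{sec:prelim}

The facts on transfer operators used in this section can be found in \cite[Ch.~2--4]{PP}.

\subsection{Histories -- Two models of disorder}
Let $(X_n)_{n\in\mathbb Z}$ be a stationary sequence of letters and let $\om_n\defeq X_nX_{n-1}\cdots$ be its \emph{history} at time $n$. We write $\Omega$ for the space of histories and $\sigma$ for the shift, so that $\sigma\om_n=\om_{n-1}$. The symbols $\Pb_x$ and $\E_x$ refer to conditioning on $\om_0=x$. The disorder is $Z_n\defeq\ee^{\xi(\om_n)}$ for a function $\xi\colon\Omega\to\R$. Define $(S_n)_{n\in\mathbb Z}$ by $S_0\defeq0$ and $S_n-S_{n-1}\defeq\log Z_n$, and set
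\[
 \Lambda(\beta)\defeq\lim_{n\to\infty}n^{-1}\log\E\,\ee^{\beta S_n}.
\]
Throughout, $\alpha>0$ satisfies $\Lambda(\alpha)=0$ and one of the following holds.
\begin{itemize}
\item[(I)] \emph{Independent disorder.} The $X_n$ are i.\,i.\,d.\ with values in a measurable space, $\xi$ depends on the first letter only, $\Pb(Z_1=1)<1$ and $\E[Z_1^\alpha\log^+Z_1]<\infty$.
\item[(H)] \emph{H\"older dependent disorder.} The alphabet $\Sigma$ is finite and $\Omega=\{x\in\Sigma^{\mathbb N}\mid A(x_k,x_{k+1})=1\ \forall k\}$ for a primitive zero-one matrix $A$. We have $\Pb_x(\om_1=y)=\ee^{\eta(y)}$ whenever $\sigma y=x$. The real functions $\eta$ and $\xi$ lie in $\mathcal F_\vartheta$ for some $\vartheta\in(0,1)$, and $\E\log Z_1<0$.
\end{itemize}
Here $\mathcal F_\vartheta$ is the Banach space of functions $g\colon\Omega\to\mathbb C$ with norm $\|g\|_\infty+|g|_\vartheta<\infty$, where $|g|_\vartheta$ is the least $C$ such that $|g(y)-g(y')|\le C\vartheta^k$ whenever $y$ and $y'$ share their first $k\ge0$ letters.

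\subsection{The transfer operator and the lattice condition}
Put $\PF_zg(x)\defeq\E_x[\ee^{zS_1}g(\om_1)]$. In (H) this is the Ruelle-Perron-Frobenius operator of the potential $\eta+z\xi$. For real $\beta$ it has the simple leading eigenvalue $\ee^{\Lambda(\beta)}$, with a strictly positive eigenfunction in $\mathcal F_\vartheta$ and a spectral gap. Moreover, $\Lambda$ is analytic and convex with $\Lambda'(0)=\E\log Z_1$. Let $h>0$ and the probability measure $\nu$ satisfy $\PF_\alpha h=h$, $\PF_\alpha^*\nu=\nu$ and $\int h\dd\nu=1$. Set $m\defeq\Lambda'(\alpha)$. In (I) let $h\defeq1$, let $\nu$ be the law of $\om_0$, and set $m\defeq\E[Z_1^\alpha\log Z_1]$. In both settings convexity gives
\[
 \Lambda<0\ \text{on }(0,\alpha)\qquad\text{and}\qquad 0<m<\infty.
\]

\begin{definition}\label{defn:lattice}
The disorder is \emph{lattice} if $\xi-\psi+\psi\circ\sigma$ takes its values in $d\mathbb Z$ for some $d>0$ and some real $\psi\in\mathcal F_\vartheta$. In (I) this is required almost surely and with $\psi=0$. We take $d$ maximal, and for $z$ in
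\[
 \ZZ\defeq\alpha+(2\pi\im/d)\mathbb Z
\]
we set $h_z\defeq\ee^{(\alpha-z)\psi}h$ and $\nu_z\defeq\ee^{(z-\alpha)\psi}\nu$. Otherwise the disorder is \emph{non-lattice}, and $\ZZ\defeq\{\alpha\}$, $h_\alpha\defeq h$, $\nu_\alpha\defeq\nu$.
\end{definition}

In (H) the numbers $\pm2\pi/d$, over all possible $d$, form a group together with $0$. It is discrete because $\xi$ has a non-zero sum along some periodic orbit. Hence a maximal $d$ exists.

\subsection{Perpetuities and amplitudes}
Fix a bounded measurable \emph{weight} $w\colon\Omega\to(0,\infty)$ and write $w_n\defeq w(\om_n)$. Only Cor.~\ref{cor:hop} needs $w\ne1$. Define
\[
 Y_k^+\defeq\sum_{j>k}\ee^{S_j-S_k},\qquad Y_k^-\defeq\sum_{i<k}w_i\,\ee^{S_k-S_i},\qquad Y^\pm\defeq Y_0^\pm .
\]
Notice that $Y_k^-$ is a function of $\om_k$.

\begin{lemma}\label{lem:mom}
For $\beta\in(0,\alpha]$ we have $\sup_x\E_x\ee^{\beta S_n}\le C_\beta\ee^{n\Lambda(\beta)}$. For $\beta\in(0,\alpha)$ both $\sup_x\E_x(Y^+)^\beta$ and $\E[(1+Y^-)^\beta(1+Y^+)^\beta]$ are finite.
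\end{lemma}
\begin{proof}
The first claim is trivial in (I). In (H), bound the constant function in $\E_x\ee^{\beta S_n}=\PF_\beta^n1(x)$ by a multiple of the positive eigenfunction. Subadditivity for $\beta\le1$, and Minkowski's inequality for $\beta>1$, then bound the moments of $Y^+$ and, by stationarity, of $Y^-$. For the product, condition on $\om_0$.
\end{proof}

For $z\in\ZZ$ we set
\begin{gather*}
 K^+(z)\defeq\int_\Omega\E_x\big[(1+Y^+)^z-(Y^+)^z\big]\dd\nu_z(x),\qquad
 K^-(z)\defeq\E\big[h_z(\om_0)\big((w_0+Y^-)^z-(Y^-)^z\big)\big],\\
 c(z)\defeq\frac{K^+(z)K^-(z)}{z\,m}.
\end{gather*}
The differences are integrals of $zv^{z-1}$ over intervals of bounded length, so they are at most $C|z|(1+Y^\pm)^{\max\{\alpha-1,0\}}$ in modulus. Thus, $|K^\pm(z)|\le C|z|$ by Lem.~\ref{lem:mom}. Clearly $c(\alpha)>0$.

\section{Limit theorems}

\subsection{Renewal, tail and singularity theorems}\label{sec:main}
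We begin with the renewal theorem that we need. Let $\{f_y\colon\R\to\R\mid y\in\Omega\}$ satisfy the following \emph{regularity conditions} for some $\delta\in(0,\alpha)$ and $C>0$.
\begin{enumerate}[label=(\Alph*)]
\item \emph{Smoothness and decay.} Each $f_y$ is $\mathcal C^3$, and $|\partial_t^j(\ee^{\alpha t}f_y(t))|\le C\ee^{-\delta|t|}$ for $0\le j\le3$.
\item \emph{Dependence on the history.} In (I), $f_y$ does not depend on $y$. In (H), $|\ee^{\alpha t}f_\cdot(t)|_\vartheta\le C\ee^{-\delta|t|}$.
\end{enumerate}
Write $\hat f_y(z)\defeq\int_\R\ee^{zt}f_y(t)\dd t$ and define the renewal function $U(t,x)\defeq\sum_{n\ge1}\E_x[f_{\om_n}(t-S_n)]$.

\begin{theorem}[Renewal theorem]\label{thm:RT}
Under (A) and (B), $\ee^{\alpha t}U(t,x)$ is bounded on $\R\times\Omega$, and for each $x$, as $t\to\infty$,
\[
 U(t,x)=\frac1m\sum_{z\in\ZZ}\ee^{-zt}h_z(x)\int_\Omega\hat f_y(z)\dd\nu_z(y)+o(\ee^{-\alpha t}).
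\]
\end{theorem}

\begin{remark}
In (H) this is the counterpart of \cite[Thm.~3.1]{Kom}. That theorem requires the sums $S_n$ to be eventually positive, whereas ours drift to $-\infty$. We therefore include a proof, which follows the method of \cite{Kom,Lalley}. Renewal theorems for increments of both signs go back in this context to \cite{GH}, and we claim no novelty for Thm.~\ref{thm:RT} itself.
\end{remark}

For a matrix $G$ let $\nn(r;G)$ be the number of its singular values that exceed $r$. Let $G_n$ be the $n\times n$ matrix with entries
\[
 (G_n)_{ij}\defeq\sqrt{w_i}\,\ee^{(S_j-S_i)/2}\,\one_{\{i<j\}},\qquad 0\le i,j<n .
\]
Denote the upper and lower limits of $n^{-1}\E\,\nn(r;G_n)$ as $n\to\infty$ by $\overline F(r)$ and $\underline F(r)$.

\begin{theorem}[Tail theorem]\label{thm:tail}
Let $F\colon(0,\infty)\to[0,1]$ be non-increasing, and suppose that for some $b\ge0$
\begin{equation}\label{eq:squeeze}
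 \underline F(r+b)\le F(r^2)\le\overline F(r-b)\qquad\text{for all }r>b.
\end{equation}
Then $s^\alpha F(s)$ is bounded and the following hold.
\begin{enumerate}
\item If the disorder is non-lattice, then $F(s)\sim c(\alpha)s^{-\alpha}$ as $s\to\infty$.
\item In either case $\sum_{z\in\ZZ}c(z)\ee^{(\alpha-z)\tau}$ is the Fourier series of a bounded periodic function $p(\tau)\ge0$. Whenever $\int_0^\infty|\varphi(u)|u^{-\alpha}\dd u<\infty$ we have, as $t\to\infty$,
\begin{equation}\label{eq:tail}
 t^\alpha\int_0^\infty\varphi(u)F(tu)\dd u=\int_0^\infty\varphi(u)u^{-\alpha}p(\log(tu))\dd u+o(1).
\end{equation}
\end{enumerate}
\end{theorem}

The last integral is a continuous periodic function of $\log t$. Comparing Fourier coefficients shows that it equals
\begin{equation}\label{eq:series}
 \sum_{z\in\ZZ}c(z)\,t^{\alpha-z}\int_0^\infty\varphi(u)u^{-z}\dd u
\end{equation}
whenever this series converges absolutely.

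\begin{theorem}[Singularity theorem]\label{thm:DH}
Let $w=1$. There is a probability measure $N$ on $[0,\infty)$ with $L(\e)=\int\log(1+\e^2s)\dd N(s)$ for $\e\in(0,1)$. For integers $1\le k<\alpha$ the numbers $\ell_k\defeq k^{-1}\int s^k\dd N(s)$ are positive and finite. With these, the remainder in \eqref{eq:exp} satisfies the following as $\e\to0$.
\begin{enumerate}
\item If $\alpha\notin\mathbb N$, then
\[
 R(\e)=\sum_{z\in\ZZ}\frac{\pi c(z)}{\sin(\pi z)}\,\e^{2z}+o(\e^{2\alpha}).
\]
The sum equals $(-1)^{\lfloor\alpha\rfloor}\Phi(\log\e^2)\,\e^{2\alpha}$, where $\Phi$ is strictly positive. It is constant for non-lattice disorder, and real-analytic and $d$-periodic for lattice disorder.
\item If $\alpha\in\mathbb N$, then $R(\e)\sim(-1)^{\alpha+1}\,2c(\alpha)\,\e^{2\alpha}\log(1/\e)$.
\end{enumerate}
\end{theorem}

\subsection{Corollaries to Thms.~\ref{thm:tail} and \ref{thm:DH}}\label{sec:cor}

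\subsubsection{The conjecture of Derrida and Hilhorst}
In (I) with $w=1$, both $Y^+$ and $Y^-$ are distributed as $Y$. Hence $K^\pm(z)=K(z)\defeq\E[(1+Y)^z-Y^z]$, and $c(\alpha)$ is given by \eqref{eq:ciid}. This yields the following.

\begin{corollary}
Let the $Z_n>0$ be i.\,i.\,d.\ with $\Pb(Z_1=1)<1$, $\E Z_1^\alpha=1$ and $\E[Z_1^\alpha\log^+Z_1]<\infty$. Then \eqref{eq:exp} and \eqref{eq:conj} hold if $\alpha\in\mathbb N$, or if the law of $\log Z_1$ is not concentrated on a discrete subgroup of $\R$. In the remaining case they hold with a positive log-periodic function in place of $C$.
\end{corollary}

\begin{remark}
The moment condition cannot be dropped. Finiteness of $m$ is used only in the key renewal theorem, which remains true for $m=\infty$ with $1/m=0$. In that case our proof gives $R(\e)=o(\e^{2\alpha})$ for $\alpha\notin\mathbb N$, contrary to \eqref{eq:conj}. On the other hand, we obtain no rate of convergence, so the error term of \cite{GGG} is not recovered.
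\end{remark}

\begin{example}
The oscillations do occur. Let $a>1$ and $q\in(0,1)$ satisfy $qa^{\alpha_\infty}=1$ with $\alpha_\infty\notin\mathbb N$. Let $Z_1=a$ with probability $q$ and $Z_1=a^{-l}$ otherwise, where $l\in\mathbb N$. Then $d=\log a$. As $l\to\infty$ the exponent $\alpha$ increases to $\alpha_\infty$. Further, $Y$ decreases to the perpetuity of the solvable model of \cite{DH}, which equals $aA_g$ with probability $(1-q)q^g$, where $A_g\defeq(a^g-1)/(a-1)$ and $g\ge0$. For $z=\alpha_\infty+2\pi\im/d$ we have $a^z=1/q$, so dominated convergence gives
\[
 K(\alpha+2\pi\im/d)\longrightarrow(1-q)\sum_{g\ge0}\big(q^gA_{g+1}^z-q^{g-1}A_g^z\big)=(1-q)\,a^z(a-1)^{-z}\ne0 .
\]
Thus, $\Phi$ is non-constant for large $l$. We do not claim this for every lattice law.
\end{example}

\subsubsection{Random walks in random environment}
Let $w=1$ and let $\varrho_k$ be as in Sec.~\ref{sec:app}.

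\begin{corollary}\label{cor:walk}
As $k\to\infty$ we have $\varrho_k=2\sum_{z\in\ZZ}c(z)\Gamma(1+z)k^{-z}+o(k^{-\alpha})$.
\end{corollary}

\subsubsection{Random hopping chains}
Let $J_k=J(\om_k)$ be positive and bounded away from zero, and put $J_k'\defeq J_k\sqrt{Z_k}$. Let $H_n$ be the symmetric tridiagonal $2n\times2n$ matrix with zero diagonal and off-diagonal entries $J_0,J_1',J_1,\dots,J_{n-1}',J_{n-1}$. Let $\mathcal N(E)$ be the upper limit of $n^{-1}$ times the expected number of eigenvalues of $H_n$ in $(0,E)$. This is the integrated density of states per cell, measured from the band centre.

\begin{corollary}\label{cor:hop}
With $w=J^{-2}$, the conclusions of Thm.~\ref{thm:tail} hold for $F(s)=\mathcal N(s^{-1/2})$. In particular, $\mathcal N(E)\sim c(\alpha)E^{2\alpha}$ as $E\to0$ for non-lattice disorder.
\end{corollary}

\begin{remark}
For independent disorder the exponent of this pseudo-gap was identified in \cite{DSS}. Cor.~\ref{cor:hop} provides the exact asymptotics.
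\end{remark}

\section{Proofs of the limit theorems and their corollaries}\label{sec:proofs}
Sec.~\ref{sec:analytic} recalls what we need on complex transfer operators. The three theorems are then proved in turn. The letter $C$ denotes constants which may change from line to line.

\subsection{Analytic properties of the Ruelle-Perron-Frobenius operator}\label{sec:analytic}
Here we assume (H).

\begin{theorem}[{\cite{Pol}, \cite[Ch.~4]{PP}}]\label{thm:Pol}
Let $z=\beta+\im\theta$. Suppose that there are $\tau\in\R$ and a real $\psi\in\mathcal F_\vartheta$ such that $\theta\xi-\tau-\psi+\psi\circ\sigma$ takes its values in $2\pi\mathbb Z$. Then $\ee^{\im\tau+\Lambda(\beta)}$ is a simple eigenvalue of $\PF_z$ on $\mathcal F_\vartheta$, and the remaining spectrum lies in a disc of smaller radius about $0$. Otherwise the spectral radius of $\PF_z$ is less than $\ee^{\Lambda(\beta)}$.
\end{theorem}

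\begin{proposition}\label{prop:poles}
The series $\sum_{n\ge1}\PF_\zeta^n$ converges and is holomorphic for $0<\Re\zeta<\alpha$. It continues holomorphically across the line $\Re\zeta=\alpha$ away from $\ZZ$. Near $z\in\ZZ$ it is the sum of a holomorphic function and the operator
\[
 g\mapsto\frac{h_z}{m(z-\zeta)}\int g\dd\nu_z .
\]
\end{proposition}
\begin{proof}
The series equals $\PF_\zeta(I-\PF_\zeta)^{-1}$. By Thm.~\ref{thm:Pol} it converges in the strip, and on the line $\Re\zeta=\alpha$ the operator $I-\PF_\zeta$ is invertible unless $\zeta\in\ZZ$. Near $\alpha$, analytic perturbation theory provides a simple eigenvalue $1+m(\zeta-\alpha)+O(|\zeta-\alpha|^2)$ with a holomorphic eigenprojection, while the remaining spectrum stays away from $1$. This gives the claim for $z=\alpha$. For $z=\alpha+\im\theta\in\ZZ$ use $\PF_{\zeta+\im\theta}\,g=\ee^{-\im\theta\psi}\PF_\zeta(\ee^{\im\theta\psi}g)$.
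\end{proof}

\subsection{Proof of the renewal theorem}

\begin{lemma}\label{lem:visits}
The sum $\sum_{n\ge1}\E_x\big[\ee^{\alpha S_n}\one_{\{S_n\in[t,t+1]\}}\big]$ is bounded uniformly in $t$ and $x$.
\end{lemma}
\begin{proof}
Let $\tau$ be the first $n\ge1$ with $S_n\in[t,t+1]$. Since $\ee^{\alpha S_n}h(\om_n)$ is a non-negative martingale, $\E_x[\ee^{\alpha S_\tau}\one_{\{\tau<\infty\}}]\le\sup h/\inf h$. By the strong Markov property the sum is at most this quantity times $\ee^\alpha\sup_y\sum_{n\ge0}\Pb_y(S_n\ge-1)$. The latter is finite by Markov's inequality and Lem.~\ref{lem:mom} with $\beta=\alpha/2$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:RT}]
Put $u(t)\defeq\ee^{\alpha t}U(t,x)$. By (A) and Lem.~\ref{lem:visits}, $u$ and $u'$ are bounded uniformly in $x$. Let
\[
 q(t)\defeq\frac1m\sum_{z\in\ZZ}\ee^{(\alpha-z)t}h_z(x)\int\hat f_y(z)\d\nu_z(y).
\]
By (A) we have $|\hat f_y(z)|\le C|z|^{-3}$ on $\ZZ$, so $q$ is bounded and Lipschitz. We must show that $u(t)-q(t)\to0$.

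\emph{Setting (I)}: Here $u=g*\mathcal U$, where $g(t)\defeq\ee^{\alpha t}f(t)$ and $\mathcal U$ is the renewal measure of the tilted law $\ee^{\alpha s}\Pb(S_1\in\mathrm ds)$. This law has mean $m$, and $g$ is directly Riemann integrable. The key renewal theorem on the line \cite[Ch.~XI.1 and XI.9]{Feller} states that $u(t)\to m^{-1}\int g$ in the non-lattice case, and that $u(t)-\frac dm\sum_{l\in\mathbb Z}g(t+ld)\to0$ in the lattice case. By Poisson summation the last term is $q(t)$.

\emph{Setting (H)}: Since $|f_y(t)|\le C\ee^{-(\alpha-\delta)t}$, Lem.~\ref{lem:mom} gives $|u(t)|\le C\ee^{\delta t}$. Let $v\defeq u-q\one_{[0,\infty)}$. For $0<\Re\zeta<\delta$, Fubini's theorem yields
\[
 \tilde v(\zeta)\defeq\int_\R\ee^{-\zeta t}v(t)\dd t=\sum_{n\ge1}\PF^n_{\alpha-\zeta}\big(\hat f_\cdot(\alpha-\zeta)\big)(x)-\frac1m\sum_{z\in\ZZ}\frac{h_z(x)\int\hat f_y(z)\dd\nu_z(y)}{z-(\alpha-\zeta)} .
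\]
By (A) and (B), $\zeta\mapsto\hat f_\cdot(\alpha-\zeta)$ is a holomorphic $\mathcal F_\vartheta$-valued function on $|\Re\zeta|<\delta$. By Prop.~\ref{prop:poles} the poles cancel, so $\tilde v$ extends continuously to the imaginary axis.

Let $\Pi$ be a Schwartz function with integral one whose Fourier transform $\tilde\Pi(\theta)\defeq\int\ee^{-\im\theta t}\Pi(t)\dd t$ has compact support. Apply Fourier inversion to $(\ee^{-\beta\,\cdot}v)*\Pi$ and let $\beta\searrow0$. This gives
\[
 v*\Pi(t)=\frac1{2\pi}\int_\R\tilde v(\im\theta)\tilde\Pi(\theta)\ee^{\im\theta t}\dd\theta,
\]
which tends to $0$ by the Riemann--Lebesgue lemma. The same holds for $\Pi_r(t)\defeq r\Pi(rt)$. As $v$ is bounded on $\R$ and Lipschitz on $[0,\infty)$, we have $\limsup_{t\to\infty}|v(t)-v*\Pi_r(t)|\le C/r$. Letting $r\to\infty$ shows that $v(t)\to0$.
\end{proof}

\subsection{Proof of the tail theorem}
Let $\mathcal T$ be the class of smooth $\phi\colon[0,\infty)\to\R$ which vanish on some interval $[0,c_0]$ and are constant on some interval $[c_1,\infty)$, with $0<c_0<c_1$. This class is invariant under $\phi\mapsto u\phi'(u)$. For $\phi\in\mathcal T$ set
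\[
 \Psi_\phi(t)\defeq\sum_{z\in\ZZ}c(z)\,t^{-z}\int_0^\infty\phi'(u)u^{-z}\dd u .
\]
The integrals decay faster than any power of $|z|$. The first lemma combines Thm.~\ref{thm:RT} with the implicit renewal argument of \cite{Goldie}.

\begin{lemma}\label{lem:perp}
For $\phi\in\mathcal T$, as $t\to\infty$,
\[
 \E\Big[\phi\Big(\frac{(w_0+Y^-)Y^+}t\Big)-\phi\Big(\frac{Y^-Y^+}t\Big)\Big]=\Psi_\phi(t)+o(t^{-\alpha}).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: The tail of $Y^+$ given the history.} Put
\[
 \Delta_\tau(v)\defeq\phi((1+v)\ee^{-\tau})-\phi(v\ee^{-\tau}),\qquad f_y(\tau)\defeq\E_y\Delta_\tau(Y^+).
\]
Both $\Delta_\tau(v)$ and $\Delta_\tau'(v)$ vanish unless $(1+v)\ee^{-\tau}\ge c_0$ and $v\ee^{-\tau}\le c_1$. Hence
\begin{equation}\label{eq:Delta}
 |\Delta_\tau(v)|+|v\Delta_\tau'(v)|\le C\min\{1,\ee^{-\tau}\}\,\one_{\{1+v\ge c_0\ee^\tau\}} .
\end{equation}
Lem.~\ref{lem:mom}, with $\beta>\alpha-1/2$, shows that $\ee^{\alpha\tau}|f_y(\tau)|$ is at most $C\ee^{-\tau/2}$ for $\tau\ge0$ and at most $C\ee^{\alpha\tau}$ for $\tau\le0$. Differentiation in $\tau$ replaces $\phi$ by $-u\phi'(u)\in\mathcal T$. Thus, (A) holds.

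Condition (B) is clear in (I). In (H), let $y$ and $y'$ share their first $k\ge1$ letters. Summing the H\"older bounds for $\eta$ shows that the laws of the future letters under $\Pb_y$ and $\Pb_{y'}$ have a density ratio within $\exp(\pm C\vartheta^k)$. Summing those for $\xi$ shows that, for the same future letters, the two values of $Y^+$ have a ratio within $\exp(\pm C\vartheta^k)$. Together with \eqref{eq:Delta} and the moment bound just used, this gives (B).

Let $g(\tau,x)\defeq\E_x\phi(Y^+\ee^{-\tau})$. From $Y_0^+=Z_1(1+Y_1^+)$ we obtain the renewal equation
\[
 g(\tau,x)=\E_x\big[g(\tau-S_1,\om_1)+f_{\om_1}(\tau-S_1)\big].
\]
Since $|g(\tau,x)|\le C\ee^{-\alpha\tau/2}$, the term $\E_xg(\tau-S_n,\om_n)$ left after $n$ iterations tends to $0$ by Lem.~\ref{lem:mom}. Thus, $g=U$. A substitution gives $\hat f_y(z)=\E_y[(1+Y^+)^z-(Y^+)^z]\int_0^\infty\phi(u)u^{-z-1}\dd u$. Now Thm.~\ref{thm:RT} shows that $|\E_x\phi(Y^+/t)|\le Ct^{-\alpha}$ for all $t>0$ and $x\in\Omega$, and that
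\begin{equation}\label{eq:Ytail}
 \E_x\phi(Y^+/t)=\frac1m\sum_{z\in\ZZ}h_z(x)K^+(z)\,t^{-z}\int_0^\infty\phi(u)u^{-z-1}\dd u+o(t^{-\alpha}).
\end{equation}

\emph{Step 2: Integration over the history.} Let $\phi_1(u)\defeq u\phi'(u)$. As $w_0$ and $Y^-$ are functions of $\om_0$, the expectation in the lemma equals
\[
 \E\int_{Y^-}^{w_0+Y^-}\E_{\om_0}\big[\phi_1(vY^+/t)\big]\,\frac{\mathrm dv}v .
\]
Apply \eqref{eq:Ytail} to $\phi_1$, with $t/v$ in place of $t$. The error is $o(t^{-\alpha})$ for fixed $v$ and $\om_0$, and it is at most $C(v/t)^\alpha$. Since $\E[(w_0+Y^-)^\alpha-(Y^-)^\alpha]<\infty$, it contributes $o(t^{-\alpha})$ by dominated convergence. The main term integrates to $\Psi_\phi(t)$.
\end{proof}

We now work on stretches of length $n=n(t)\defeq\lceil t^\kappa\rceil$, where $\kappa>0$ is fixed so that
\begin{equation}\label{eq:kappa}
 4(1+\alpha)\kappa<\min\{1/4,\alpha/2\}.
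\end{equation}
Put $\beta_0\defeq\min\{1,\alpha/2\}$ and
\[
 V\defeq\sum_{0\le i<j<n}w_i\,\ee^{S_j-S_i}.
\]
We use two consequences of Lem.~\ref{lem:mom}. First, Markov's inequality with exponent $\alpha-\kappa/2$ gives, for every $c'>0$,
\begin{equation}\label{eq:edge}
 \Pb\big((1+Y^-)(1+Y^+)\ge c't\big)\le Ct^{-\alpha+\kappa/2}\le Cn\,t^{-\alpha-\kappa/2}.
\end{equation}
Second, $\E_x\ee^{\alpha S_k}\le C$ for all $k$ and $x$. Moreover, a sum of at most $l$ non-negative terms with $\alpha$-th moments at most $C$ has $\alpha$-th moment at most $Cl^{1+\alpha}$. In particular, $\E V^\alpha\le Cn^{2(1+\alpha)}$.

\begin{lemma}\label{lem:V}
For $\phi\in\mathcal T$ we have $n^{-1}\E\phi(V/t)=\Psi_\phi(t)+o(t^{-\alpha})$.
\end{lemma}
\begin{proof}
For $0\le k<n$ let $\tilde Y_k^\pm$ be the sums $Y_k^\pm$ restricted to indices in $\{0,\dots,n-1\}$, and let $V_k\defeq\sum_{0\le i<j\le k}w_i\ee^{S_j-S_i}$. The terms of $V$ with $i<k$ add up to $\tilde Y_k^-\tilde Y_k^++V_k$. Those with $i=k$ add up to $w_k\tilde Y_k^+$. Telescoping gives
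\begin{equation}\label{eq:tele}
 \phi\Big(\frac Vt\Big)=\sum_{k=0}^{n-1}\bigg[\phi\Big(\frac{(w_k+\tilde Y_k^-)\tilde Y_k^++V_k}t\Big)-\phi\Big(\frac{\tilde Y_k^-\tilde Y_k^++V_k}t\Big)\bigg].
\end{equation}

We first delete $V_k$ from both arguments. The change in the $k$-th summand is a second difference of $\phi$. Since $\phi$, $\phi'$ and $\phi''$ are bounded and all four arguments are at most $V/t$, it is bounded by
\[
 C\min\{1,\tilde Y_k^+/t\}\min\{1,V_k/t\}\,\one_{\{V\ge c_0t\}}.
\]
This is at most $Ct^{-1/4}\one_{\{V\ge c_0t\}}$ unless both $\tilde Y_k^+$ and $V_k$ exceed $t^{3/4}$. As $V_k$ is a function of $\om_k$, conditioning on $\om_k$ shows that the latter event has probability at most $Cn^{3(1+\alpha)}t^{-3\alpha/2}$. By \eqref{eq:kappa} the expected change is therefore at most
\[
 Cn^{2(1+\alpha)}t^{-\alpha-1/4}+Cn^{3(1+\alpha)}t^{-3\alpha/2}=o(t^{-\alpha}),
\]
uniformly in $k$.

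Next, we replace $\tilde Y_k^\pm$ by $Y_k^\pm$. If $\log^2t\le k\le n-\log^2t$, each argument changes by at most $B_k/t$. Here $B_k$ is the sum of $w_i\ee^{S_j-S_i}$ over $i\le k<j$ with $j-i\ge\log^2t$. The expected change of the summand is at most
\[
 C\,\E\min\{1,B_k\}\le C\,\E B_k^{\beta_0}\le C\sum_{l\ge\log^2t}l\,\ee^{l\Lambda(\beta_0)}=o(t^{-\alpha}).
\]
For the other $O(\log^2t)$ values of $k$, both the old and the new summand are bounded by $C\one_{\{(w_k+Y_k^-)Y_k^+\ge c_0t\}}$. By \eqref{eq:edge} these contribute $o(nt^{-\alpha})$ in total.

After these changes, every summand of \eqref{eq:tele} has the expectation computed in Lem.~\ref{lem:perp}, by stationarity.
\end{proof}

For the next lemma we recall two facts on the singular values $g_1\ge g_2\ge\cdots$ of a matrix $G$. The first is Ky Fan's inequality \cite{Bhatia},
\begin{equation}\label{eq:KyFan}
 \nn(r+r';G+G')\le\nn(r;G)+\nn(r';G').
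\end{equation}
In particular, adding $G'$ moves each $g_j$ by at most $\|G'\|$. The second follows from Jensen's inequality: for $0<\beta\le1$,
\begin{equation}\label{eq:Schatten}
 \sum_jg_j^{2\beta}=\operatorname{tr}(G^*G)^\beta\le\sum_j\big((G^*G)_{jj}\big)^\beta\le\sum_{i,j}|G_{ij}|^{2\beta}.
\end{equation}

\begin{lemma}\label{lem:blocks}
Let $F$ be as in Thm.~\ref{thm:tail} and let $\gamma\in(0,1)$. As $t\to\infty$, uniformly for $u$ in compact subsets of $(0,\infty)$,
\[
 n^{-1}\Pb\big(V>(1+\gamma)ut\big)-o(t^{-\alpha})\le F(ut)\le n^{-1}\Pb\big(V>(1-\gamma)ut\big)+o(t^{-\alpha}).
\]
\end{lemma}
\begin{proof}
Let $r\defeq\sqrt{ut}$ and fix $\gamma'\in(0,1/8)$. In computing $\overline F$ and $\underline F$ we may restrict to the matrices $G_{ln}$ with $l\to\infty$, because adding fewer than $n$ rows and columns changes $\nn$ by at most $2n$. Cut $G_{ln}$ into $n\times n$ blocks and write
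\[
 G_{ln}=G^0+G^1+G^2,
\]
where $G^0$ contains the diagonal blocks, $G^1$ the blocks directly above them and $G^2$ the rest.

\emph{The off-diagonal blocks.} The singular values of $G^1$ are those of its blocks. The block whose columns start at $k$ has the entries $\sqrt{w_i}\,\ee^{(S_k-S_i)/2}\cdot\ee^{(S_j-S_k)/2}$. It thus has rank one and squared norm at most $Y_k^-(1+Y_k^+)$. By \eqref{eq:edge},
\[
 (ln)^{-1}\E\,\nn(\gamma'r;G^1)\le Ct^{-\alpha-\kappa/2}.
\]
All non-zero entries of $G^2$ have $j-i>n$. By \eqref{eq:Schatten},
\[
 (ln)^{-1}\E\,\nn(\gamma'r;G^2)\le C(\gamma'r)^{-2\beta_0}\sum_{k>n}\ee^{k\Lambda(\beta_0)}=o(t^{-\alpha}).
\]
The blocks of $G^0$ are distributed as $G_n$, and $b\le\gamma'r$ for large $t$. Hence \eqref{eq:KyFan} and \eqref{eq:squeeze} give
\begin{equation}\label{eq:oneblock}
 n^{-1}\E\,\nn\big((1+3\gamma')r;G_n\big)-o(t^{-\alpha})\le F(r^2)\le n^{-1}\E\,\nn\big((1-3\gamma')r;G_n\big)+o(t^{-\alpha}).
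\end{equation}

\emph{A diagonal block has essentially rank one.} Let $g_1\ge g_2\ge\cdots$ be the singular values of $G_n$, so that $V=\sum_jg_j^2$. By the Cauchy--Binet formula, $W\defeq\sum_{i<j}g_i^2g_j^2$ is the sum of the squared $2\times2$ minors of $G_n$. Consider the minor with rows $i<i'$ and columns $j<j'$. If $i'<j$, its two products are equal and it vanishes. Otherwise its entry in position $(i',j)$ is zero. Thus,
\[
 W=\sum_{0\le i<j\le i'<j'<n}w_iw_{i'}\,\ee^{S_j-S_i}\,\ee^{S_{j'}-S_{i'}}.
\]
The two exponentials involve disjoint time intervals. Conditioning on $\om_{i'}$ shows that each term has $\alpha$-th moment at most $C$, whence $\E W^\alpha\le Cn^{4(1+\alpha)}$. Moreover,
\[
 (V-g_1^2)^2\le V(V-g_1^2)\le V^2-\sum_jg_j^4=2W.
\]
Therefore $V-g_1^2\le\gamma'r^2$ outside an event of probability at most $Cn^{4(1+\alpha)}t^{-2\alpha}=o(t^{-\alpha})$. Since $\nn\le n$, that event is negligible in \eqref{eq:oneblock}. Outside it we have $g_2^2\le\gamma'r^2<(1-3\gamma')^2r^2$, and so
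\[
 \nn\big((1-3\gamma')r;G_n\big)\le\one_{\{V>(1-3\gamma')^2r^2\}},\qquad
 \nn\big((1+3\gamma')r;G_n\big)\ge\one_{\{V>((1+3\gamma')^2+\gamma')r^2\}}.
\]
Choosing $\gamma'$ small in terms of $\gamma$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:tail}]
Let $0\le\varphi\in\mathcal C_c^\infty(0,\infty)$ and $\phi(v)\defeq\int_0^v\varphi$. For $\lambda>0$ we have $\int\varphi(u)\Pb(V>\lambda ut)\dd u=\E\phi(V/(\lambda t))$. Integrate Lem.~\ref{lem:blocks} against $\varphi$ and apply Lem.~\ref{lem:V} to $\phi(\cdot/(1\pm\gamma))$. This gives
\[
 \Psi_\phi((1+\gamma)t)-o(t^{-\alpha})\le\int\varphi(u)F(tu)\dd u\le\Psi_\phi((1-\gamma)t)+o(t^{-\alpha}).
\]
For $\gamma\le1/2$ we have $|\Psi_\phi((1\pm\gamma)t)-\Psi_\phi(t)|\le C\gamma t^{-\alpha}$. Letting $\gamma\to0$ yields
\begin{equation}\label{eq:smooth}
 \int\varphi(u)F(tu)\dd u=\Psi_\phi(t)+o(t^{-\alpha}).
\end{equation}
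By linearity this holds for all $\varphi\in\mathcal C_c^\infty(0,\infty)$. Taking $\varphi\ge0$ supported in $[1/2,1]$ and using the monotonicity of $F$ shows that $s^\alpha F(s)$ is bounded.

In the non-lattice case let $p\defeq c(\alpha)$. In the lattice case the non-negative functions $\tau\mapsto\ee^{\alpha(\tau+jd)}F(\ee^{\tau+jd})$ have a weak-$*$ limit point $p\in L^\infty(\R)$ as $j\to\infty$. By \eqref{eq:smooth}, $p$ equals the periodic distribution $\sum_zc(z)\ee^{(\alpha-z)\tau}$. In both cases \eqref{eq:smooth} is now \eqref{eq:tail} for $\varphi\in\mathcal C_c^\infty(0,\infty)$. Both integral terms of \eqref{eq:tail} are bounded by $C\int|\varphi|u^{-\alpha}\dd u$ uniformly in $t$, so (ii) follows by density. Part (i) follows from (ii), applied to $\one_{[1-\gamma,1]}$ and $\one_{[1,1+\gamma]}$, and the monotonicity of $F$.
\end{proof}

\subsection{Proof of the singularity theorem and of the corollaries}
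Let $w=1$ and $\lambda\defeq\e^2$. Let $T$ be the $n\times n$ matrix, indexed by $0,\dots,n-1$, whose only non-zero entries are $T_{k-1,k}\defeq\sqrt{Z_k}$. Then $G_n=T(I-T)^{-1}$. Let $D_n(\lambda)$ be the upper left entry of $M_n\cdots M_1$.

\begin{lemma}\label{lem:roots}
There are $s_1,\dots,s_n\ge0$, not depending on $\lambda$, such that
\[
 D_n(\lambda)=\prod_{j=1}^n(1+\lambda s_j)\qquad\text{and}\qquad|\sqrt{s_j}-g_j|\le1,
\]
where $g_1\ge\dots\ge g_n$ are the singular values of $G_n$.
\end{lemma}
\begin{proof}
Write $M_k\cdots M_1(1,0)^\top=(D_k,v_k)^\top$. Then $D_{k+1}=D_k+\e v_k$ and $v_k=Z_k(\e D_{k-1}+v_{k-1})$. Eliminating $v$ gives
\[
 D_{k+1}=(1+Z_k)D_k-(1-\lambda)Z_kD_{k-1},\qquad D_0=D_1=1.
\]
Put $\mu\defeq\sqrt{1-\lambda}$. Since $I+T^*T=\operatorname{diag}(1,1+Z_1,\dots,1+Z_{n-1})$, this is the recursion for a tridiagonal determinant, namely
\begin{equation}\label{eq:det}
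 D_n(\lambda)=\det\big(I+T^*T-\mu(T+T^*)\big).
\end{equation}
The matrix in \eqref{eq:det} equals $\frac{1+\mu}2(I-T)^*(I-T)+\frac{1-\mu}2(I+T)^*(I+T)$, and $\det(I-T)=1$. Hence
\[
 D_n(\lambda)=\prod_{j=1}^n\Big(\frac{1+\mu}2+\frac{1-\mu}2q_j^2\Big),
\]
where $q_1\ge\dots\ge q_n$ are the singular values of $Q\defeq(I+T)(I-T)^{-1}=I+2G_n$.

Conjugation by $\operatorname{diag}((-1)^k)$ turns $T$ into $-T$ and thus $Q$ into $Q^{-1}$. So the $q_j\ne1$ come in pairs $q,1/q$. Such a pair contributes the factor $1+\frac\lambda4(q-1/q)^2$, and $q_j=1$ contributes the factor $1$. Set $s_j\defeq\frac14(q_j-1/q_j)^2$ if $q_j>1$, and $s_j\defeq0$ otherwise. In either case $|\sqrt{s_j}-q_j/2|\le1/2$, and $|q_j/2-g_j|\le1/2$ by \eqref{eq:KyFan}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:DH}]
Let $\|\cdot\|$ be the sum of the entries of a non-negative matrix. The first column of $M_1$ is entrywise at least $\e$ times the second, and $D_{n+1}=(1,\e)M_n\cdots M_1(1,0)^\top$. Thus,
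\[
 \tfrac12\e^2\|M_n\cdots M_1\|\le D_{n+1}\le\|M_n\cdots M_1\|.
\]
By Lem.~\ref{lem:roots} it follows that $L(\e)=\lim_n\int\log(1+\lambda s)\dd N_n(s)$, where $N_n\defeq n^{-1}\E\sum_j\delta_{s_j}$. By \eqref{eq:Schatten} and Lem.~\ref{lem:mom}, $\int s^{\beta_0}\dd N_n$ is bounded in $n$. Hence a subsequence of $(N_n)$ converges weakly to a probability measure $N$, and
\[
 L(\e)=\int\log(1+\lambda s)\dd N(s)=\int_0^\infty\frac{F(u/\lambda)}{1+u}\dd u,\qquad F(s)\defeq N((s,\infty)).
\]
The portmanteau theorem and Lem.~\ref{lem:roots} give
\[
 F(r^2)\le\overline F(r-1)\qquad\text{and}\qquad F(r^2)\ge N\big([(r+1)^2,\infty)\big)\ge\underline F(r+2).
\]
So \eqref{eq:squeeze} holds with $b=2$, and Thm.~\ref{thm:tail} applies. In particular, $\ell_j=\int_0^\infty s^{j-1}F(s)\dd s$ is positive and finite for $1\le j<\alpha$. Let $k\defeq\lceil\alpha\rceil-1$. Inserting $\frac1{1+u}=\sum_{j=1}^k(-u)^{j-1}+\frac{(-u)^k}{1+u}$ gives \eqref{eq:exp} with
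\[
 R(\e)=(-1)^k\int_0^\infty\frac{u^k}{1+u}F(u/\lambda)\dd u .
\]

\emph{Case $\alpha\notin\mathbb N$}: Here $k=\lfloor\alpha\rfloor$ and $-1<k-\alpha<0$. So \eqref{eq:tail} applies to $\varphi(u)=u^k/(1+u)$ with $t=1/\lambda$. It yields $R(\e)=(-1)^k\lambda^\alpha(\Phi(\log\lambda)+o(1))$, where
\[
 \Phi(\tau)\defeq\int_0^\infty\frac{u^{k-\alpha}}{1+u}\,p(\log u-\tau)\dd u .
\]
This is strictly positive, as $p\ge0$ has mean $c(\alpha)>0$. For $z\in\ZZ$ we have
\[
 \int_0^\infty\frac{u^{k-z}}{1+u}\dd u=\frac{(-1)^k\pi}{\sin(\pi z)},
\]
which decays exponentially in $|z|$. Now \eqref{eq:series} gives the stated series and the analyticity of $\Phi$.

\emph{Case $\alpha\in\mathbb N$}: Here $k=\alpha-1$. As $s^\alpha F(s)$ is bounded,
\[
 (-1)^{\alpha+1}\lambda^{-\alpha}R(\e)=\int_0^\infty\frac{s^{\alpha-1}F(s)}{1+\lambda s}\dd s=\int_1^{1/\lambda}s^{\alpha-1}F(s)\dd s+O(1).
\]
Put $d\defeq1$ in the non-lattice case. Then \eqref{eq:tail} with $\varphi(u)=u^{\alpha-1}\one_{[1,\ee^d]}(u)$ shows that $\int_t^{t\ee^d}s^{\alpha-1}F(s)\dd s\to d\,c(\alpha)$ as $t\to\infty$. Summing over consecutive intervals, the right hand side above is asymptotic to $c(\alpha)\log(1/\lambda)=2c(\alpha)\log(1/\e)$.
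\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:walk}]
Let $P_n$ be the transition matrix of the walk on $\{0,\dots,n-1\}$, reflected at $0$ and killed on reaching $n$. Both $P_n$ and $(I+T^*T)^{-1}(T+T^*)$ are tridiagonal with zero diagonal, and they have the same products of opposite off-diagonal entries. Hence they have the same characteristic polynomial. By \eqref{eq:det} and Lem.~\ref{lem:roots},
\[
 \det(I-\mu P_n)=\frac{D_n(1-\mu^2)}{D_n(1)}=\prod_{j=1}^n\Big(1-\mu^2\frac{s_j}{1+s_j}\Big).
\]
Thus, $\operatorname{tr}P_n^{2k}=2\sum_j(s_j/(1+s_j))^k$. All but $O(k)$ diagonal entries of $P_n^{2k}$ have expectation $\varrho_k$. Letting $n\to\infty$ along the subsequence defining $N$ gives
\[
 \varrho_k=2\int\Big(\frac s{1+s}\Big)^k\dd N(s)=2\int_0^\infty\varphi_k(u)F(ku)\dd u,\qquad\varphi_k(u)\defeq u^{-2}\Big(1+\frac1{ku}\Big)^{-k-1}.
\]
For $k\ge k_0>\alpha+1$ we have $\varphi_k(u)\le u^{-2}(1+1/(k_0u))^{-k_0}$. So $\varphi_k\to u^{-2}\ee^{-1/u}$ in $L^1(u^{-\alpha}\mathrm du)$. Since $\int_0^\infty u^{-2-z}\ee^{-1/u}\dd u=\Gamma(1+z)$, the claim follows from \eqref{eq:tail} and \eqref{eq:series}.
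\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:hop}]
The positive eigenvalues of $H_n$ are the singular values of the bidiagonal matrix $B\defeq(I-T)\operatorname{diag}(J_k)$. With $w=J^{-2}$ we have $B^{-1}=\operatorname{diag}(J_k^{-1})+G_n$. The number of eigenvalues in $(0,E)$ is $\nn(1/E;B^{-1})$. By \eqref{eq:KyFan}, condition \eqref{eq:squeeze} holds with $b=\sup J^{-1}$.
\end{proof}

\end{document}
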